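\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
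\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Stability of Hausdorff--Young and entropic uncertainty]{Dimension-free stability of the sharp Hausdorff--Young inequality and of the entropic uncertainty principle, with applications to orthants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Heisenberg uncertainty principle and the logarithmic Sobolev inequality are known to be stable with constants independent of the dimension. Both follow from the entropic uncertainty principle of Hirschman and Beckner, which in turn follows from the sharp Hausdorff--Young inequality. We prove dimension-free stability for these two stronger inequalities. For all $n\ge1$ and $1<p<2$, the normalized Hausdorff--Young deficit on $\R^n$ is at least $c\,(p-1)(2-p)$ times the squared distance to the Gaussians, where $c>0$ is universal. The exponent of the distance and the dependence on $n$ and $p$ are optimal. This determines, up to a universal factor, the constant in the stability theorem of Christ. Letting $p\to2$, we obtain quadratic stability of the entropic uncertainty principle with a universal constant. On an orthant with $k$ walls, the entropic bound improves by an amount of exact order $k$. The proof combines stochastic localization with a local analysis that is uniform in $n$ and $p$.
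\end{abstract}

\maketitle

\section{Introduction}

The Heisenberg uncertainty principle (HUP) is the inequality
\begin{equation}\label{HUP}
\|\nabla u\|_{L^2(\R^n)}\,\bigl\||x|u\bigr\|_{L^2(\R^n)}\ge\frac n2\,\|u\|_{L^2(\R^n)}^2 .
\end{equation}
It belongs to the family of $L^2$-Caffarelli--Kohn--Nirenberg inequalities. Lam, Lodha, Lu and Sengupta \cite{LLLS} found the sharp constants, the extremizers and stability estimates for this family on the orthants
\[
\R^n_{k,+}=\{x\in\R^n:\ x_{n-k+1}>0,\dots,x_n>0\}.
\]
In the case of \eqref{HUP}, the $k$ walls replace $n$ by $n+2k$.

The stability problem goes back to a question of Brezis and Lieb \cite{BL} on the Sobolev inequality, which was answered by Bianchi and Egnell \cite{BE}. One asks whether the deficit in a sharp inequality controls the distance to its extremizers. Much recent work concerns the size of the stability constant, and especially its dependence on the dimension. Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} found the optimal dependence for the Sobolev inequality and obtained a dimension-free constant for the logarithmic Sobolev inequality. Chen, Lu and Tang \cite{CLT} gave explicit bounds for the Hardy--Littlewood--Sobolev inequality. For the HUP, after the work of McCurdy and Venkatraman \cite{MV} and Fathi \cite{Fa}, the sharp result is due to Cazacu, Flynn, Lam and Lu \cite{CFLL}.

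\begin{theorema}\label{ThA}
For every real $u\in H^1(\R^n)$ with $|x|u\in L^2(\R^n)$,
\[
\|\nabla u\|_2\,\bigl\||x|u\bigr\|_2-\frac n2\|u\|_2^2\ \ge\ \inf_{\alpha\in\R,\ \beta>0}\bigl\|u-\alpha e^{-\beta|x|^2}\bigr\|_2^2 .
\]
\end{theorema}

Theorem \ref{ThA} and its weighted and higher order extensions \cite{DLLN1,DLLN2,LLLS} rest on writing the deficit as a quadratic form with a spectral gap. The stronger forms of the uncertainty principle have no such representation, and they are the subject of this paper.

Let $\widehat f(\xi)=\int e^{-2\pi i x\cdot\xi}f(x)\,dx$, let $1<p<2$ and $q=p/(p-1)$. The sharp Hausdorff--Young inequality of Babenko \cite{Ba} and Beckner \cite{Be} reads
\begin{equation}\label{HY}
\|\widehat f\|_{q}\le A_p^n\|f\|_p,\qquad A_p=\bigl(p^{1/p}q^{-1/q}\bigr)^{1/2}.
\end{equation}
By a theorem of Lieb \cite{Li}, its nonzero extremizers form the set
\[
\cG=\bigl\{\lambda e^{-x\cdot Qx+\beta\cdot x}:\ \lambda\in\C\setminus\{0\},\ \beta\in\C^n,\ Q\text{ real symmetric positive definite}\bigr\}.
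\]
Write $h(\varrho)=-\int\varrho\log\varrho$ for the entropy of a probability density. Differentiating \eqref{HY} at $p=2$ gives the entropic uncertainty principle \cite{Hi,Be,BM}: if $\|f\|_2=1$, then
\begin{equation}\label{EUP}
\delta(f):=h(|f|^2)+h(|\widehat f|^2)-n\log\frac e2\ \ge\ 0 .
\end{equation}
Its equality cases are described in \cite{OP}. Inequality \eqref{EUP} implies both \eqref{HUP} and the logarithmic Sobolev inequality \cite{Ca}. The stability of \eqref{HY} was established by Christ \cite{Ch}.

\begin{theorema}\label{ThB}
For each $n\ge1$ and $1<p<2$ there is $c(n,p)>0$ such that, for $0\neq f\in L^p(\R^n)$,
\[
\frac{\|\widehat f\|_q}{A_p^n\|f\|_p}\le1-c(n,p)\,\frac{\dist_{L^p}(f,\cG)^2}{\|f\|_p^2}.
\]
\end{theorema}

From now on $c(n,p)$ denotes the largest such constant. The proof in \cite{Ch} uses additive combinatorics and compactness, and gives no quantitative lower bound for $c(n,p)$. In particular, Theorem \ref{ThB} cannot be differentiated at $p=2$. We are not aware of an earlier quadratic stability estimate for \eqref{EUP}, even for $n=1$.

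We measure distances after mapping $L^p$ to the unit sphere of $L^2$. For $1<p\le2$ and $f\ne0$ put
\[
M_pf=\frac{|f|^{p/2-1}f}{\|f\|_p^{p/2}},\qquad d_p(f)=\inf_{f_0\in\cG}\|M_pf-M_pf_0\|_2 .
\]
The set $M_p\cG$ consists of the Gaussians of unit $L^2$ norm, for every $p$. Moreover $\dist_{L^p}(f,\cG)\le3\,d_p(f)\|f\|_p$; see \eqref{mazur}. Our main result is the following.

\begin{theorem}[Stability of the Hausdorff--Young inequality]\label{Th:HY}
There is a universal constant $c>0$ such that, for all $n\ge1$, $1<p<2$ and $0\ne f\in L^p(\R^n)$,
\begin{equation}\label{mainHY}
\frac{\|\widehat f\|_q}{A_p^n\|f\|_p}\le1-c\,(p-1)(2-p)\,d_p(f)^2 .
\end{equation}
Moreover, there are universal constants $c_1,c_2>0$ such that the best constant in Theorem \ref{ThB} satisfies
\begin{equation}\label{twosided}
c_1(p-1)(2-p)\le c(n,p)\le c_2(p-1)(2-p).
\end{equation}
The exponent $2$ of the distance cannot be lowered.
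\end{theorem}

Because the factor $2-p$ has the correct order, the estimate survives the limit $p\to2$.

\begin{theorem}[Stability of the entropic uncertainty principle]\label{Th:EUP}
There is a universal constant $c>0$ with the following property. Let $n\ge1$, let $f\in L^2(\R^n)\cap L^{p_1}(\R^n)$ for some $1\le p_1<2$, and suppose that $\|f\|_2=1$ and that $h(|f|^2)$ and $h(|\widehat f|^2)$ are finite. Then
\[
h(|f|^2)+h(|\widehat f|^2)-n\log\frac e2\ \ge\ c\inf_{f_0\in\cG,\ \|f_0\|_2=1}\|f-f_0\|_2^2 .
\]
\end{theorem}

The hypotheses hold for every normalized $f\in H^1(\R^n)$ with $|x|f\in L^2(\R^n)$. For such $f$ we deduce stability of the two weaker inequalities. Put $\phi_0=2^{n/4}e^{-\pi|x|^2}$.

\begin{corollary}\label{Cor}
If $f\in H^1(\R^n)$, $|x|f\in L^2(\R^n)$ and $\|f\|_2=1$, then, with a universal $c>0$,
\begin{gather}
n\log\Bigl(\frac2n\|\nabla f\|_2\bigl\||x|f\bigr\|_2\Bigr)\ge c\,d_2(f)^2,\label{corHUP}\\
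\frac1{2\pi}\|\nabla f\|_2^2+h(|f|^2)-n+\frac n2\log2\ \ge\ c\inf_{\vartheta\in\R,\ x_0\in\R^n}\bigl\|f-e^{i\vartheta}\phi_0(\cdot-x_0)\bigr\|_2^2 .\label{corLS}
\end{gather}
\end{corollary}

Inequality \eqref{corLS} is the dimension-free logarithmic Sobolev stability theorem of \cite{DEFFL}, without its explicit constant. Thus Theorem \ref{Th:EUP} contains that theorem.

We now return to orthants. As in \cite{LLLS}, a function on $\R^n_{k,+}$ is identified with its extension that is odd in each of the last $k$ variables. The Fourier transform then diagonalizes the Dirichlet Laplacian of the orthant. The next result is the nonlinear counterpart of the shift from $n$ to $n+2k$.

\begin{theorem}[Orthants]\label{Th:orthant}
There is a universal $c>0$ such that, if $1\le k\le n$, $1<p<2$ and $f\in L^p(\R^n)$ is odd in each of $x_{n-k+1},\dots,x_n$, then
\[
\|\widehat f\|_q\le A_p^n\bigl(1-c(p-1)(2-p)\bigr)^k\|f\|_p .
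\]
The infimum of $\delta(f)$ over all functions with these symmetries that satisfy the hypotheses of Theorem \ref{Th:EUP} lies between $ck$ and $k/c$.
\end{theorem}

\begin{remark}
The proof of Theorem \ref{Th:HY} is effective, but we have not computed a numerical value of $c$. We do not determine the exact infimum in Theorem \ref{Th:orthant}; for earlier work on the entropy of odd functions see \cite{Sa}.
\end{remark}

To reach $p\to1$ we need to treat $f$ and its dual function symmetrically. For nonzero $f,g\in L^p(\R^n)$ set
\[
\rho(f,g)=\frac{\re\int\overline g\,\widehat f\,d\xi}{A_p^n\|f\|_p\|g\|_p}\le1 .
\]
We call $(f_0,g_0)$ an \emph{extremal pair} if $f_0\in\cG$ and $g_0$ is a positive multiple of $|\widehat f_0|^{q-2}\widehat f_0$. Let
\[
D(f,g)^2=\inf\bigl\{\|M_pf-M_pf_0\|_2^2+\|M_pg-M_pg_0\|_2^2:\ (f_0,g_0)\text{ an extremal pair}\bigr\}.
\]

\begin{theorem}[Bilinear form]\label{Th:pair}
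There is a universal $c>0$ such that, for all $n\ge1$, $1<p<2$ and nonzero $f,g\in L^p(\R^n)$,
\[
1-\rho(f,g)\ge c\,(p-1)(2-p)\,D(f,g)^2 .
\]
\end{theorem}

Let us describe the proof and its sources. As in \cite{DEFFL}, a monotone flow reduces the problem to a neighbourhood of the extremizers. Rearrangement is of no use for the Fourier transform. We use instead Eldan's stochastic localization \cite{El}, in the form given in \cite{EM}; it was applied to the logarithmic Sobolev deficit in \cite{ELS}. We show that $\rho_+^p$ is a submartingale along this process. This is a continuous version of the tensorization arguments of Beckner \cite{Be} and Lieb \cite{Li}, and a related monotone flow appears in \cite{Ja}.

The local analysis starts from Beckner's Gaussian form of \eqref{HY}. The second variation, and the splitting of a perturbation into small and large values, already appear in \cite{Ch}. The difficulty is that the deficit vanishes as $p\to1$ and as $p\to2$, while the natural error terms do not. Near $p=2$ we derive an approximate Euler--Lagrange equation from a nonnegative weighted quadratic form. We control its nonlinear terms by a variant of Feissner's inequality \cite{Fe}. Away from $p=2$ we apply \eqref{HY} to amplified copies of the large values of the perturbation.

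The paper is organized as follows. Section \ref{S:prelim} contains the Gaussian formulation and an identity for the deficit. Sections \ref{S:near} and \ref{S:away} prove local stability near $p=2$ and away from $p=2$. Section \ref{S:global} proves Theorems \ref{Th:pair} and \ref{Th:HY}. Section \ref{S:entropy} proves Theorems \ref{Th:EUP} and \ref{Th:orthant} and Corollary \ref{Cor}. The Appendix shows that nearest extremal pairs exist.

\section{Preliminaries}\label{S:prelim}

The letters $c,C$ denote positive universal constants that may change from line to line. We put
\[
\nu=p-1,\qquad \tau=\frac2p-1 .
\]
Then $0<\nu,\tau<1$ and
\[
\frac1p=\frac{1+\tau}2,\quad\frac1q=\frac{1-\tau}2,\quad 1-\nu=p\tau,\quad q\nu=p,\quad(q-1)\nu=1,\quad\nu=\frac{1-\tau}{1+\tau}\le e^{-2\tau}.
\]

\subsection{Symmetries}
The map $M_p$ is continuous from $L^p\setminus\{0\}$ to $L^2$, so $d_p$ and $D$ are continuous. If $\|f\|_p=1$ and $\zeta=M_pf$, then $f=|\zeta|^\tau\zeta$. We have the pointwise bound
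\[
\bigl||\zeta|^\tau\zeta-|\zeta_0|^\tau\zeta_0\bigr|\le(1+\tau)\max(|\zeta|,|\zeta_0|)^\tau|\zeta-\zeta_0| .
\]
With H\"older's inequality it gives
\begin{equation}\label{mazur}
\|f-f_0\|_p\le3\|M_pf-M_pf_0\|_2\qquad\text{if }\|f\|_p=\|f_0\|_p=1 .
\end{equation}

Let $\mathsf U$ be a composition of an invertible affine change of variables, a modulation and a multiplication by a constant of modulus one. Its conjugate $\mathsf U'$ by the Fourier transform is, up to a positive factor, of the same type. The maps $(f,g)\mapsto(\mathsf Uf,\mathsf U'g)$ preserve $\rho$ and $D$, as does multiplication of $f$ or $g$ by a positive constant. Together they act transitively on the extremal pairs.

\subsection{The Gaussian formulation}
Let $\gamma$ be the standard Gaussian density on $\R^n$; we use the same letter for the measure. From here to the end of Section \ref{S:away}, the integral $\E$ and the norms $\|\cdot\|_r$ refer to $\gamma$. We use the \emph{real} scalar product $\ip uv=\re\E\,\overline uv$.

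Let $\cH_k$ be the complex span of the Hermite polynomials of degree $k$, and $\cH_k^\R$ its real part. Let $N$ be the operator equal to $k$ on $\cH_k$. Nelson's theorem \cite{Ne} states that
\begin{equation}\label{nelson}
\bigl\|(r-1)^{-N/2}\phi\bigr\|_r\le\|\phi\|_2\qquad(r\ge2).
\end{equation}
In particular,
\begin{equation}\label{L4}
\|\phi\|_4\le3^{k/2}\|\phi\|_2\qquad\text{if $\phi$ is a polynomial of degree at most }k .
\end{equation}

Put $T=(-i\sqrt\nu)^N$, and write
\[
f=F\gamma^{1/p},\qquad g\Bigl(\frac y{2\pi\sqrt{pq}}\Bigr)=G(y)\gamma(y)^{1/p}.
\]
A computation with $F=e^{z\cdot x-z\cdot z/2}$ shows that $\widehat f(y/(2\pi\sqrt{pq}))$ is a fixed positive multiple of $TF(y)\gamma(y)^{1/q}$; see \cite{Be}. The choice $F=G=1$ is an extremal pair. Hence $\rho(f,g)=\ip G{TF}/(\|F\|_p\|G\|_p)$, and \eqref{HY} becomes
\begin{equation}\label{GHY}
\|Tw\|_q\le\|w\|_p,\qquad\|T^*w\|_q\le\|w\|_p .
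\end{equation}

For $z\in\C$ define
\[
Jz=\nu\re z+i\im z,\qquad Kz=z+\tau\re z,\qquad|z|_J^2=\nu(\re z)^2+(\im z)^2 .
\]
These act pointwise on functions, and $\|\phi\|_J^2=\E|\phi|_J^2$. Note that $JKz=z-\tau\re z$. We split $L^2(\gamma)=\R\oplus\cT\oplus\cX$, where
\[
\cT=i\R\oplus\cH_1\oplus\cH_2^\R,\qquad\cX=i\cH_2^\R\oplus\bigoplus_{k\ge3}\cH_k .
\]
The summands are invariant under $T$, $T^*$, $J$ and $K$.

\begin{lemma}\label{L:S}
The real-linear operator $S=J^{-1/2}TJ^{-1/2}$ is orthogonal on $\cT$. Its norm is at most $\nu^{k/2-1}$ on $\cH_k$ for $k\ge2$, and at most $\nu^{\max(1,k/4)}$ on $\cX\cap\cH_k$.
\end{lemma}

\begin{proof}
The operator $T$ multiplies norms in $\cH_k$ by $\nu^{k/2}$. It preserves $\cH_k^\R$ and $i\cH_k^\R$ for even $k$, and exchanges them for odd $k$. So $S$ multiplies norms by $\nu^{k/2-1}$ on $\cH_k^\R$ and by $\nu^{k/2}$ on $i\cH_k^\R$ if $k$ is even. It multiplies them by $\nu^{(k-1)/2}$ if $k$ is odd. All the claims follow.
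\end{proof}

\subsection{Pointwise estimates}
For $w,z\in\C$ let
\[
\Psi(w)=\frac{|1+w|^p-1}p-\re w,\quad U(z)=|1+z|^\tau(1+z)-1,\quad m(z)=\max(1,|1+z|)^\tau .
\]
The function $\Psi$ is convex and nonnegative. We write $\cI(w)=\E\Psi(w)$ for a function $w$.

\begin{lemma}\label{L:point}
The following estimates hold, with $U=U(z)$ and $m=m(z)$.
\begin{enumerate}
\item[(i)] $\frac12m|z|\le|U|\le2m|z|$ and $\Psi(U)\ge\frac\nu2|U|^2/m^2$.
\item[(ii)] $c|z|_J^2\le\Psi(U)\le C|z|^2$.
\item[(iii)] If $|w|\le\frac12$, then $c|w|_J^2\le\Psi(w)\le C|w|_J^2$. If $|z|\le\frac18$, then
\[
|U-Kz|_J\le C|z||z|_J,\qquad\tfrac12|Kz|_J^2\le(1+C|z|)\Psi(U).
\]
\item[(iv)] If $|w|\ge2$ and $\Lambda\ge2$, then $\Psi(\Lambda w)\le C\Lambda^p\log\Lambda\ \Psi(w-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two formulas. The first is Taylor's formula
\begin{equation}\label{taylor}
\Psi(w)=\int_0^1(1-s)|1+sw|^{p-2}\Bigl(\nu|w|^2+(1-\nu)\frac{(\im w)^2}{|1+sw|^2}\Bigr)ds .
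\end{equation}
The second is
\begin{equation}\label{polar}
\Psi(w-1)=\chi(|w|)+|w|-\re w,\qquad\chi(s)=\int_1^s(\sigma^\nu-1)\,d\sigma\ge0 .
\end{equation}
By concavity of the integrand, $\frac s4(s^\nu-1)\le\chi(s)\le s(s^\nu-1)$ for $s\ge2$.

(i) The upper bound for $|U|$ is the pointwise inequality preceding \eqref{mazur}. With $\zeta=1+z$,
\[
\re(\overline zU)=\tfrac12(|\zeta|^\tau+1)|z|^2+\tfrac12(|\zeta|^\tau-1)(|\zeta|^2-1)\ge\tfrac12m|z|^2 ,
\]
which gives the lower bound. Since $|1+sU|^{p-2}\ge\max(1,|1+U|)^{p-2}=m^{-2}$, the last claim follows from \eqref{taylor}.

(ii) By (i), $\Psi(U)\ge\frac\nu8|z|^2$. Write $1+U=re^{i\vartheta}$, so that $(\im z)^2=r^p\sin^2\vartheta$. If $r\le2$, this is at most $4r(1-\cos\vartheta)$. If $r>2$, it is at most $2r(1-\cos\vartheta)+r(r^\nu-1)$. In both cases \eqref{polar} gives $(\im z)^2\le C\Psi(U)$. The upper bound follows from \eqref{taylor} if $|z|\le\frac18$, and from $\Psi(U)\le|\zeta|^2+|U|$ otherwise.

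(iii) We have $|w|_J^2=\nu|w|^2+(1-\nu)(\im w)^2$. So \eqref{taylor} gives the first claim, and also $|\Psi(w)-\frac12|w|_J^2|\le C|w||w|_J^2$ for $|w|\le\frac12$. For $|z|\le\frac18$ we have $|U-Kz|\le C|z|^2$ and $\im(U-Kz)=(|\zeta|^\tau-1)\im z$. This gives the second claim. The third follows from these estimates and (ii).

(iv) We have $|1+\Lambda w|-\re(1+\Lambda w)\le\Lambda(|w|-\re w)$ and $1\le|1+\Lambda w|\le2\Lambda|w|$. For $s\ge2$,
\[
(2\Lambda s)^\nu-1\le(2\Lambda)^\nu\bigl(s^\nu-1+\nu\log(2\Lambda)\bigr)\le C\Lambda^\nu\log\Lambda\,(s^\nu-1).
\]
Hence $\chi(2\Lambda s)\le C\Lambda^p\log\Lambda\,\chi(s)$, and \eqref{polar} concludes the proof.
\end{proof}

\subsection{An identity for the deficit}\label{S:setting}
Suppose that $0<\eps:=D(f,g)\le1$. By Lemma \ref{L:nearest}, the infimum defining $D$ is attained. Using the symmetries, we may assume that it is attained at $F=G=1$ and that $\|F\|_p=\|G\|_p=1$. Define $a,b,u,v$ by
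\[
u=F-1=U(a),\qquad v=G-1=U(b).
\]
Then
\[
\|1+a\|_2=\|1+b\|_2=1,\qquad\|a\|_2^2+\|b\|_2^2=\eps^2 .
\]
This notation is kept in Sections \ref{S:near} and \ref{S:away}, together with
\[
\Delta=1-\rho(f,g),\qquad\cE=\cI(u)+\cI(v).
\]
The normalization gives $\re\E u=-\cI(u)$ and $\re\E v=-\cI(v)$. Expanding $\ip{1+v}{T(1+u)}$, we obtain the identity
\begin{equation}\label{identity}
\Delta=\cE-\ip v{Tu}.
\end{equation}
By Lemma \ref{L:point}(ii),
\begin{equation}\label{Ebounds}
c\nu\eps^2\le c\bigl(\|a\|_J^2+\|b\|_J^2\bigr)\le\cE\le C\eps^2 .
\end{equation}

For $\phi\in\cT$ and small real $s$, the functions $F_s=e^{s\phi}/\|e^{s\phi}\|_p$ and $G_s=|TF_s|^{q-2}TF_s$ correspond to an extremal pair. Their derivatives at $s=0$ are $\phi$ and $J^{-1}T\phi$. The derivative of $w\mapsto|w|^{p/2-1}w$ at $w=1$ is $K^{-1}$. Minimality therefore gives
\begin{equation}\label{orth}
\ip a{K^{-1}\phi}+\ip b{K^{-1}J^{-1}T\phi}=0\qquad\text{for all }\phi\in\cT .
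\end{equation}

\section{Local stability near $p=2$}\label{S:near}

In this section $\tau\le\frac14$. We put
\[
\mu(N)=\min(N+1,1/\tau).
\]
Our first lemma is a uniform version of Feissner's second order logarithmic Sobolev inequality \cite{Fe}.

\begin{lemma}\label{L:mult}
Let $V\ge0$ and $\E e^{2V}\le16$. For $\phi\in L^2(\gamma)$,
\[
\|\min(1,\tau V)\phi\|_2+\|(e^{\tau V}-1)T\phi\|_2\le C\tau\|\mu(N)\phi\|_2 .
\]
The same holds with $T^*$ in place of $T$.
\end{lemma}

\begin{proof}
Let $\Pi_\lambda$ be the projection onto the degrees at most $\lambda/4$. We have $\gamma(V>\lambda)\le16e^{-2\lambda}$. By H\"older's inequality and \eqref{L4},
\[
\|\one_{\{V>\lambda\}}\phi\|_2\le2e^{-\lambda/2}3^{\lambda/8}\|\phi\|_2+\|(1-\Pi_\lambda)\phi\|_2 .
\]
Note that $e^{-\lambda/2}3^{\lambda/8}\le e^{-\lambda/3}$. Square, multiply by $2\lambda$ and integrate over $0<\lambda<1/\tau$. This gives
\[
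\|\min(V,1/\tau)\phi\|_2^2\le C\|\phi\|_2^2+2\|\min(4N,1/\tau)\phi\|_2^2 ,
\]
which bounds the first term.

On $\{V\le1/\tau\}$ we have $e^{\tau V}-1\le2\tau V$, and we apply the bound just proved to $T\phi$. On $\{V>1/\tau\}$ we split $\phi=\phi'+\phi''$ with $\phi'=\Pi_{1/\tau}\phi$. By \eqref{GHY},
\[
\|e^{\tau V}T\phi''\|_2\le\|e^{\tau V}\|_{2/\tau}\|T\phi''\|_q\le4\|\phi''\|_2\le16\tau\|\mu(N)\phi\|_2 .
\]
Since $4\tau\le1$, we have $\E e^{4\tau V}\one_{\{V>1/\tau\}}\le16e^{-1/\tau}$. By \eqref{L4},
\[
\|\one_{\{V>1/\tau\}}e^{\tau V}T\phi'\|_2\le2e^{-1/(4\tau)}3^{1/(8\tau)}\|\phi\|_2\le C\tau\|\phi\|_2 .\qedhere
\]
\end{proof}

Let $W_1,W_2$ be positive functions, and let $\kappa\ge(\E W_i^{2/\tau})^\tau$ for $i=1,2$. H\"older's inequality gives $\|\phi\|_p^2\le\kappa\|\phi/W_i\|_2^2$. By \eqref{GHY}, therefore,
\begin{equation}\label{B}
\cB[\phi,\psi]:=\kappa\|\phi/W_1\|_2^2+\kappa\|\psi/W_2\|_2^2-2\ip\psi{T\phi}\ge0
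\end{equation}
on the real vector space $W_1L^2\times W_2L^2$. We use this form twice, with different weights. For $0<\eta\le\frac12$, let
\[
\sigma=\E|a|^2\one_{\{|a|>\eta\}}+\E|b|^2\one_{\{|b|>\eta\}}\le\eps^2
\]
be the mass of the large values.

\begin{lemma}\label{L:EL}
There are universal constants $\eta\in(0,\frac12]$ and $C_1$ such that
\[
\eps^2\le C_1\Bigl(\frac\Delta\tau+\sigma\Bigr).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the weights.} Let $W(z)=\max(\frac12,|1+z|)^\tau$, $W_1=W(a)$ and $W_2=W(b)$. Then $\E W_1^{2/\tau}\le1+\frac14\gamma(|a|>\frac12)\le1+\sigma$, and likewise for $W_2$. So \eqref{B} holds with $\kappa=1+\tau\sigma$. Since $\|F/W_1\|_2\le1$ and $\|G/W_2\|_2\le1$,
\begin{equation}\label{BFG}
\cB[F,G]\le2\Delta+2\tau\sigma .
\end{equation}
Define $R_\pm$ by
\[
1+U(z)=1+Kz+R_+(z),\qquad\frac{1+U(z)}{W(z)^2}=1+JKz+R_-(z).
\]
With $\zeta=1+z$, this means
\[
R_+=(|\zeta|^\tau-1)\zeta-\tau\re z,\qquad R_-=(|\zeta|^\tau W^{-2}-1)\zeta+\tau\re z .
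\]
For $|z|\le\frac12$ we have $|R_\pm|\le C\tau|z|^2$. For all $z$, with $\ell(z)=\log(e+|z|)$,
\begin{equation}\label{R}
|R_+|\le C|z|\bigl(e^{\tau\ell(z)}-1\bigr),\qquad|R_-|\le C|z|\min\bigl(1,\tau\ell(z)\bigr).
\end{equation}
Indeed, for $|z|>\frac12$ one uses $|\zeta|\le\min(3|z|,e^{\ell(z)})$ if $|\zeta|\ge1$, and $|\zeta|\log(1/|\zeta|)\le1$ if $|\zeta|<1$.

\emph{Step 2: the test functions.} Consider the symmetric operator
\[
\mathbf L(\phi,\psi)=(J\phi-T^*\psi,\ J\psi-T\phi),\qquad\mathbf L=J^{1/2}\begin{pmatrix}1&-S^*\\-S&1\end{pmatrix}J^{1/2}.
\]
It commutes with $N$, and we apply Lemma \ref{L:S}, recalling that $\nu\ge\frac35$. On $\cT\times\cT$, its kernel is $\{(\phi,J^{-1}T\phi):\phi\in\cT\}$ and its nonzero eigenvalues are at least $2\nu$. On $(\cX\cap\cH_k)^2$,
\[
\mathbf L\ge\nu(1-\nu^{k/4})\ge\nu(1-e^{-k\tau/2})\ge c\tau\mu(k).
\]
Let $\tilde a=a-\re\E a$ and $\tilde b=b-\re\E b$. By \eqref{orth}, the pair $(K^{-1}\tilde a,K^{-1}\tilde b)$ is orthogonal to the kernel. Hence there are $\phi,\psi\in\cT\oplus\cX$ with
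\begin{equation}\label{test}
\mathbf L(\phi,\psi)=\tau(K^{-1}\tilde a,K^{-1}\tilde b),\qquad\|\mu(N)\phi\|_2+\|\mu(N)\psi\|_2\le C\eps .
\end{equation}
Since $\kappa W_i^{-2}\le1+C\tau$ and $1-\nu\le2\tau$,
\begin{equation}\label{Btest}
\cB[\phi,\psi]\le\ip{\mathbf L(\phi,\psi)}{(\phi,\psi)}+C\tau\eps^2\le C\tau\eps^2 .
\end{equation}

\emph{Step 3: the approximate Euler--Lagrange equation.} The bilinear form associated with $\cB$, evaluated at $(F,G)$ and $(\phi,\psi)$, equals
\[
\Theta=\kappa\ip{F/W_1^2}\phi+\kappa\ip{G/W_2^2}\psi-\ip G{T\phi}-\ip F{T^*\psi}.
\]
The Cauchy--Schwarz inequality for $\cB$, with \eqref{BFG} and \eqref{Btest}, gives
\[
|\Theta|\le C\tau\eps\,(\Delta/\tau+\sigma)^{1/2}.
\]
Replacing $\kappa$ by $1$ changes $\Theta$ by at most $C\tau\sigma\eps$. After this change we insert the expansions of Step 1. The constant terms vanish, because $\re\E\phi=\re\E\psi=0$. The linear terms add up to
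\[
\ip{(Ka,Kb)}{\mathbf L(\phi,\psi)}=\tau\bigl(\|\tilde a\|_2^2+\|\tilde b\|_2^2\bigr)\ge\tfrac12\tau\eps^2 ,
\]
since $\re\E a=-\frac12\|a\|_2^2$ and $\re\E b=-\frac12\|b\|_2^2$. The remaining terms are
\[
\ip{R_-(a)}\phi+\ip{R_-(b)}\psi-\ip{R_+(b)}{T\phi}-\ip{R_+(a)}{T^*\psi}.
\]
In each of them, the set where the argument of $R_\pm$ has modulus at most $\eta$ contributes at most $C\tau\eta\eps^2$. On the complement we use \eqref{R}, the Cauchy--Schwarz inequality and Lemma \ref{L:mult} with $V=\ell(a)$ or $V=\ell(b)$. This is allowed because $\E(e+|a|)^2\le16$, and likewise for $b$. By \eqref{test}, the contribution is at most $C\tau\sqrt\sigma\,\eps$. Altogether,
\[
\tfrac12\tau\eps^2\le C\tau\eps\,(\Delta/\tau+\sigma)^{1/2}+C\tau\eta\eps^2 .
\]
It remains to choose $\eta$ small.
\end{proof}

\begin{proposition}\label{P:near}
There are universal constants $\tau_1,\eps_1,c>0$ such that $\Delta\ge c\tau\eps^2$ whenever $\tau\le\tau_1$ and $\eps\le\eps_1$.
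\end{proposition}

\begin{proof}
Take $\eta$ and $C_1$ from Lemma \ref{L:EL}. Put $\lambda=\max(4,256C_1)$ and $\tau_1=1/\lambda$. We now use the weights
\[
W_1=m(a)\exp\bigl(\tau\lambda\one_{\{|a|>\eta\}}\bigr),\qquad W_2=m(b)\exp\bigl(\tau\lambda\one_{\{|b|>\eta\}}\bigr).
\]
For small $\eps_1$ we have $\E W_i^{2/\tau}\le2+e^{2\lambda}(1+1/\eta)^2\eps^2\le3$. So \eqref{B} holds with $\kappa=1+2\tau\ge3^\tau$. We apply it to $(u,v)$. By \eqref{identity} and Lemma \ref{L:point}(i),
\[
\Delta\ge\frac12\E\,\frac{|u|^2}{m(a)^2}\Bigl(\nu-(1+2\tau)\exp\bigl(-2\tau\lambda\one_{\{|a|>\eta\}}\bigr)\Bigr)+(\text{the same for }v,b).
\]
Since $\nu\ge1-2\tau$ and $\tau\lambda\le1$, the bracket is at least $\frac12\tau\lambda\one_{\{|a|>\eta\}}-4\tau$. Using Lemma \ref{L:point}(i) again, we get
\[
\Delta\ge\frac{\tau\lambda}{16}\,\sigma-8\tau\eps^2 .
\]
Thus $C_1\sigma\le C\Delta/\tau+\frac12\eps^2$, and Lemma \ref{L:EL} completes the proof.
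\end{proof}

\section{Local stability away from $p=2$}\label{S:away}

In this section $\tau\ge\tau_1$, so that $\nu\le\nu_1:=e^{-2\tau_1}<1$. The number $\nu$ may be arbitrarily small. For this reason all error terms have to be compared with $\cE$, and not with $\eps^2$.

Let $T_0w=Tw-\E w$. For $w\in L^p(\gamma)$ put
\[
\cN(w)=\max\bigl(\|1+T_0w\|_q,\ \|1+T_0^*w\|_q\bigr)-1 .
\]
This functional is convex and nonnegative.

\begin{lemma}\label{L:N}
Let $w,w'\in L^p(\gamma)$.
\begin{enumerate}
\item[(i)] If $\E|w'|+\cI(w')\le1$, then $\ip{w'}{T_0w}$ and $\ip{w'}{T_0^*w}$ are at most $\cI(w')+2\cN(w)$.
\item[(ii)] If $|\E w|\le\frac14$, then $\cN(w)\le C\cI(2w)$.
\item[(iii)] If $\|w\|_2\le\frac1{20}$, then $\cN(w)\le C\|w\|_J^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue for $T$; the proofs for $T^*$ are identical. By concavity of $s\mapsto s^{1/p}$,
\begin{equation}\label{pnorm}
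\|1+w\|_p\le1+\re\E w+\cI(w).
\end{equation}

(i) H\"older's inequality and \eqref{pnorm} give
\[
1+\re\E w'+\ip{w'}{T_0w}=\ip{1+w'}{1+T_0w}\le\bigl(1+\re\E w'+\cI(w')\bigr)\bigl(1+\cN(w)\bigr).
\]

(ii) By \eqref{GHY}, \eqref{pnorm} and the convexity of $\Psi$,
\[
\cN(w)\le\cI(w-\E w)\le\tfrac12\cI(2w)+\tfrac12\Psi(-2\E w).
\]
Lemma \ref{L:point}(iii) and Jensen's inequality give $\Psi(-2\E w)\le C\Psi(2\E w)\le C\cI(2w)$.

(iii) By convexity it suffices to treat two cases, each with $s:=\|w\|_2\le\frac1{10}$. Put $\phi=Tw$.

First let $w\in\cH_1$. Then $\phi$ is a complex linear form, $q\|\phi\|_2^2=ps^2\le\frac14$, and $\|\re\phi\|_2^2=\nu\|\im w\|_2^2$. We use $|1+\phi|^2\le\exp(2\re\phi+|\phi|^2)$ and compute the Gaussian integrals:
\[
\E|1+\phi|^q\le\bigl(\E e^{2q\re\phi}\bigr)^{1/2}\bigl(\E e^{q|\phi|^2}\bigr)^{1/2}\le\exp\bigl(q^2\|\re\phi\|_2^2+q\|\phi\|_2^2\bigr).
\]
Hence $\log\|1+\phi\|_q\le p\|\im w\|_2^2+\nu s^2\le C\|w\|_J^2$.

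Next let $w\in\bigoplus_{k\ge2}\cH_k$. For $2\le r\le q$ we have $\nu(r-1)\le1$, so \eqref{nelson} gives $\|\phi\|_r\le\nu(r-1)s$. Taylor's formula gives
\[
|1+\phi|^q\le1+q\re\phi+q^2|\phi|^2(1+|\phi|)^{q-2}.
\]
For $t\ge0$,
\[
t^2(1+t)^{q-2}\le e^qt^q+\sum_{0\le j\le q-2}\frac{q^jt^{j+2}}{j!}.
\]
This is clear for $t\ge1$. For $t<1$ it follows from $(1+t)^{q-2}\le e^{qt}$. Since $\E\phi=0$ and $q\nu\le2$, we obtain
\[
\E|1+\phi|^q\le1+q^2(es)^q+\sum_{j\ge0}\frac{(2(j+2)s)^{j+2}}{j!}\le1+Cs^2 .
\]
Thus $\|1+\phi\|_q\le1+Cs^2/q\le1+C\nu s^2\le1+C\|w\|_J^2$.
\end{proof}

\begin{proposition}\label{P:away}
There are universal constants $\eps_2,c>0$ such that $\Delta\ge c\nu\eps^2$ whenever $\tau\ge\tau_1$ and $\eps\le\eps_2$.
\end{proposition}

\begin{proof}
By \eqref{identity} and \eqref{Ebounds}, it is enough to prove that
\begin{equation}\label{goal}
\ip v{Tu}\le\frac{1+\nu_1}2\,\cE .
\end{equation}
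We use parameters $\Lambda\ge2$, $0<\eta\le\frac18$ and $k\in\mathbb N$, to be fixed at the end. The constants $C$ do not depend on them, and $\eps$ is small in terms of them.

\emph{Step 1: the constant modes.} We have
\[
\ip v{Tu}=\cI(u)\cI(v)+\im\E u\,\im\E v+\ip v{T_0u}.
\]
Since $\im u=|1+a|^\tau\im a$ and $\bigl||1+a|^\tau-1\bigr|\le|a|$, we get from \eqref{Ebounds}
\[
|\im\E u-\im\E a|\le C\eps\sqrt\cE,\qquad|\im\E a|\le C\sqrt\cE .
\]
The same holds for $v$ and $b$. Taking $\phi=i$ in \eqref{orth} gives $\im\E a=-\im\E b$. Therefore
\begin{equation}\label{step1}
\ip v{Tu}\le\ip v{T_0u}+C\eps\,\cE .
\end{equation}

\emph{Step 2: the large values.} Put $u^\flat=F\one_{\{|F|>2\}}$ and $u^\sharp=u-u^\flat$, and split $v$ in the same way. Where $|F|>2$ we have $u^\sharp=-1$ and $|a|\ge\sqrt2-1$. Elsewhere $|u|\le C|a|$ and $|\im u|\le2|\im a|$. It follows that
\begin{equation}\label{sharp}
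\|u^\sharp\|_2\le C\eps,\qquad\|u^\sharp\|_J^2\le C\cE,\qquad\E|u^\flat|\le C\eps^2 .
\end{equation}
By Lemma \ref{L:point}(iv), $\cI(tu^\flat)\le Ct^p\log t\ \cE$ for all $t\ge2$. These bounds also hold for $v$.

Let $\Lambda'=\Lambda^{p/2}$. Lemma \ref{L:N}(ii), (iii) and the convexity of $\cN$ give
\[
\cN(\Lambda'v)\le\tfrac12\cN(2\Lambda'v^\sharp)+\tfrac12\cN(2\Lambda'v^\flat)\le C\Lambda^p\log\Lambda\ \cE,\qquad\cN(\Lambda'u^\sharp)\le C\Lambda^p\cE .
\]
Apply Lemma \ref{L:N}(i) with $(w',w)=(\Lambda u^\flat,\Lambda'v)$ and with $(w',w)=(\Lambda v^\flat,\Lambda'u^\sharp)$, and divide by $\Lambda\Lambda'$. Since $1-p/2\ge\tau_1/2$, we obtain
\begin{equation}\label{step2}
\ip v{T_0u}-\ip{v^\sharp}{T_0u^\sharp}=\ip v{T_0u^\flat}+\ip{v^\flat}{T_0u^\sharp}\le C\Lambda^{-\tau_1/2}\log\Lambda\ \cE .
\end{equation}

\emph{Step 3: linearization.} By Lemma \ref{L:S}, $|\ip\psi{T_0\phi}|\le\|\phi\|_J\|\psi\|_J$. Suppose in addition that $\phi$ or $\psi$ is supported in a set of measure at most $\eps^2/\eta^2$. Then
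\begin{equation}\label{smallset}
|\ip\psi{T_0\phi}|\le\omega\|\phi\|_J\|\psi\|_J,\qquad\omega:=3^{k/2}(\eps/\eta)^{1/2}+\nu_1^{(k-1)/2}.
\end{equation}
To see this, let $w$ be supported in such a set. By duality, H\"older's inequality and \eqref{L4}, its projection onto the degrees at most $k$ has norm at most $3^{k/2}(\eps/\eta)^{1/2}\|w\|_2$. Apply this to $w=J^{1/2}\phi$ or $w=J^{1/2}\psi$, and use Lemma \ref{L:S} on the higher degrees. The same proof gives \eqref{smallset} with $P_\cX T$ in place of $T_0$, where $P_\cX$ is the projection onto $\cX$.

On $\{|a|\le\eta\}$ we have $u^\sharp=u$ and $|u-Ka|_J\le C\eta|a|_J$, by Lemma \ref{L:point}(iii). The complement has measure at most $\eps^2/\eta^2$. The same is true for $v$ and $b$. By \eqref{Ebounds}, \eqref{sharp} and \eqref{smallset},
\begin{equation}\label{step3}
\ip{v^\sharp}{T_0u^\sharp}\le\ip{Kb}{T_0Ka}+C(\eta+\omega)\cE .
\end{equation}

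\emph{Step 4: the second variation.} Let $a_*$ and $b_*$ be the components of $a$ and $b$ in $\cH_1\oplus\cH_2^\R$. By \eqref{orth}, $a_*=-KT^*J^{-1}K^{-1}b_*$. Hence
\[
\ip{Kb_*}{TKa_*}=-\ip{Kb_*}{TK^2T^*J^{-1}K^{-1}b_*}\le0 ,
\]
because $J$, $K$ and $TK^2T^*$ act as positive scalars on each of $\cH_1^\R$, $i\cH_1^\R$ and $\cH_2^\R$.

Put $a'=a\one_{\{|a|\le\eta\}}$ and $b'=b\one_{\{|b|\le\eta\}}$. Using \eqref{smallset}, Lemma \ref{L:S} and Lemma \ref{L:point}(iii) in turn, we get
\begin{align}
\ip{Kb}{T_0Ka}&\le\ip{Kb}{P_\cX TKa}\le\ip{Kb'}{P_\cX TKa'}+C\omega\cE\notag\\
&\le\frac\nu2\bigl(\|Ka'\|_J^2+\|Kb'\|_J^2\bigr)+C\omega\cE\le(\nu+C\eta+C\omega)\cE .\label{step4}
\end{align}

Combining \eqref{step1}, \eqref{step2}, \eqref{step3} and \eqref{step4} yields
\[
\ip v{Tu}\le\Bigl(\nu_1+C\bigl(\eps+\eta+\omega+\Lambda^{-\tau_1/2}\log\Lambda\bigr)\Bigr)\cE .
\]
Choose $\Lambda$ and $k$ large and $\eta$ small, and then choose $\eps_2$ small. This gives \eqref{goal}.
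\end{proof}

\section{From local to global stability: proofs of Theorems \ref{Th:pair} and \ref{Th:HY}}\label{S:global}

We return to Lebesgue measure. By Propositions \ref{P:near} and \ref{P:away}, there are universal constants $\eps_0\in(0,1)$ and $c_0\in(0,\frac12)$ such that
\begin{equation}\label{local}
1-\rho(f,g)\ge c_0\nu\tau D(f,g)^2\qquad\text{whenever }D(f,g)\le\eps_0 .
\end{equation}
The next lemma says that Gaussian localization improves the quotient on average. Let $k_t$ be the centered Gaussian probability density with covariance $t^{-1}I$, and write $\rho_+=\max(\rho,0)$.

\begin{lemma}\label{L:loc}
Let $f,\varphi$ be nonzero Schwartz functions and let $t>0$. For $y\in\R^n$ put
\[
f_y=f\,k_t(\cdot-y)^{1/p},\qquad\varphi_y=\varphi\,k_t(\cdot-y)^{1/q}.
\]
Then
\[
\rho_+(f,\widehat\varphi)^p\le\int_{\R^n}\rho_+(f_y,\widehat{\varphi_y})^p\,\frac{\|f_y\|_p^p}{\|f\|_p^p}\,dy .
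\]
\end{lemma}

\begin{proof}
Let $w=k_t^{1/q}$. Since $\widehat w$ is an extremizer of \eqref{HY}, we have $A_p^n\|\widehat w\|_p=\|w\|_q=1$. Also
\[
\widehat{\varphi_y}(\xi)=\int\widehat\varphi(\xi-\eta)\,\widehat w(\eta)\,e^{-2\pi i\eta\cdot y}\,d\eta .
\]
We apply Minkowski's inequality, which is allowed because $p\le q$, and then \eqref{HY} in the variable $\eta$:
\[
\Bigl\|\,\|\widehat{\varphi_y}(\xi)\|_{L^p_\xi}\Bigr\|_{L^q_y}\le\Bigl\|\,\|\widehat{\varphi_y}(\xi)\|_{L^q_y}\Bigr\|_{L^p_\xi}\le A_p^n\|\widehat\varphi\|_p\|\widehat w\|_p=\|\widehat\varphi\|_p .
\]
Next, $\int\overline\varphi f\,dx=\iint\overline{\varphi_y}f_y\,dx\,dy$. By Parseval's formula, this gives
\[
\rho(f,\widehat\varphi)\|f\|_p\|\widehat\varphi\|_p=\int\rho(f_y,\widehat{\varphi_y})\,\|f_y\|_p\|\widehat{\varphi_y}\|_p\,dy .
\]
H\"older's inequality in $y$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:pair}]
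By continuity and density we may assume that $g=\widehat\varphi$, and that $f$ and $\varphi$ are nonzero polynomials multiplied by $e^{-\pi|x|^2}$. In view of \eqref{local}, we may also assume that $D(f,g)>\eps_0$.

Let $X$ be a random vector with density $|f|^p/\|f\|_p^p$. Let $(B_t)$ be an independent standard Brownian motion in $\R^n$. Put
\[
Y_t=tX+B_t,\qquad e_t(x)=e^{Y_t\cdot x-t|x|^2/2},\qquad f^{t}=fe_t^{1/p},\qquad\varphi^{t}=\varphi e_t^{1/q},
\]
and
\[
\rho_t=\rho(f^t,\widehat{\varphi^t}),\qquad D_t=D(f^t,\widehat{\varphi^t}).
\]
The functions $f^t$ and $\varphi^t$ depend continuously on $t\ge0$ in the Schwartz space. So $\rho_t$ and $D_t$ have continuous paths.

Let $0\le s<t$. By Bayes' formula, the conditional density of $X$ given $(Y_r)_{r\le s}$ is proportional to $|f^s|^p$. Hence
\[
y=\frac{Y_t-Y_s}{t-s}=X+\frac{B_t-B_s}{t-s}
\]
has conditional density $(|f^s|^p*k_{t-s})/\|f^s\|_p^p$. Moreover $e_t/e_s$ is a positive multiple of $k_{t-s}(\cdot-y)$. Lemma \ref{L:loc}, applied to $f^s$, $\varphi^s$ and $t-s$, now shows that $(\rho_t)_+^p$ is a submartingale with values in $[0,1]$.

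We identify its limit. Almost surely, $y_t=Y_t/t\to X$ and $f(X)\varphi(X)\ne0$. After the substitution $x=y_t+z/\sqrt t$, and up to positive factors, $f^t$ and $\varphi^t$ become
\[
f(y_t+z/\sqrt t)\,e^{-|z|^2/(2p)}\qquad\text{and}\qquad\varphi(y_t+z/\sqrt t)\,e^{-|z|^2/(2q)} .
\]
These converge in the Schwartz space to $f(X)e^{-|z|^2/(2p)}$ and $\varphi(X)e^{-|z|^2/(2q)}$. The function $e^{-|z|^2/(2p)}$ and the Fourier transform of $e^{-|z|^2/(2q)}$ form an extremal pair. Let $\vartheta$ be the argument of $f(X)\overline{\varphi(X)}$. By the invariance of $\rho$ and $D$,
\[
\rho_t\to\rho_\infty:=\cos\vartheta,\qquad\lim_{t\to\infty}D_t^2\le|e^{i\vartheta}-1|^2=2(1-\rho_\infty).
\]

Let $\theta=\inf\{t:D_t\le\eps_0\}\in(0,\infty]$. If $\theta<\infty$, then $D_\theta=\eps_0$ by continuity, and \eqref{local} gives $\rho_\theta\le1-c_0\nu\tau\eps_0^2$. If $\theta=\infty$, then $\rho_\infty\le1-\frac12\eps_0^2\le1-c_0\nu\tau\eps_0^2$. The optional stopping theorem therefore yields
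\[
\rho(f,g)\le1-c_0\nu\tau\eps_0^2 .
\]
Since $D(f,g)^2\le8$ and $\tau\ge\frac12(2-p)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:HY}]
Take $g=|\widehat f|^{q-2}\widehat f$ in Theorem \ref{Th:pair}. Then $\rho(f,g)$ is the left-hand side of \eqref{mainHY}, and $D(f,g)\ge d_p(f)$. This proves \eqref{mainHY}. The lower bound in \eqref{twosided} follows from \eqref{mazur}.

For the upper bound, fix $n$ and $p$. In the Gaussian formulation take $F=1+sH$, where $H=x_1^3-3x_1$ and $s\downarrow0$. Then $\E H^2=6$ and $TF=1+is\nu^{3/2}H$. Hence
\[
1-\frac{\|TF\|_{L^q(\gamma)}}{\|F\|_{L^p(\gamma)}}=3\nu(1-\nu^2)s^2+o(s^2)\le6(p-1)(2-p)s^2+o(s^2).
\]
A Gaussian within distance $O(s)$ of $1$ equals $1+P+o(s)$ in $L^p(\gamma)$, where $P$ is a polynomial of degree at most two. The bounded function
\[
\psi=\sin x_1-\tfrac12e^{3/2}\sin2x_1
\]
is orthogonal in $L^2(\gamma)$ to all such polynomials, while $\E\psi H=3e^{-1/2}$. Testing against $\psi$ shows that the $L^p(\gamma)$ distance from $F$ to the Gaussians is at least $cs+o(s)$. This gives the upper bound in \eqref{twosided}. It also shows that the exponent $2$ cannot be lowered.
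\end{proof}

\section{The entropic uncertainty principle on $\R^n$ and on orthants: proofs of Theorems \ref{Th:EUP} and \ref{Th:orthant}}\label{S:entropy}

\begin{proof}[Proof of Theorem \ref{Th:EUP}]
Let $p\uparrow2$. For $s>0$, the quotient $(s^p-s^2)/(2-p)$ decreases to $-s^2\log s$, and $(s^q-s^2)/(q-2)$ decreases to $s^2\log s$. For $p\ge p_1$ we have $f\in L^p$ and $\widehat f\in L^q$. Monotone convergence therefore gives
\[
\log\|f\|_p=\frac{2-p}4\,h(|f|^2)+o(2-p),\qquad\log\|\widehat f\|_q=-\frac{2-p}4\,h(|\widehat f|^2)+o(2-p).
\]
Also $\log A_p=-\frac{2-p}4\log\frac e2+o(2-p)$. Hence
\begin{equation}\label{limit}
-\log\frac{\|\widehat f\|_q}{A_p^n\|f\|_p}=\frac{2-p}4\,\delta(f)+o(2-p).
\end{equation}
By dominated convergence $M_pf\to f$ in $L^2$, so $d_p(f)\to d_2(f)$. The theorem now follows from \eqref{mainHY}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Gaussians maximize entropy for a given second moment. Applied to $|f|^2$ and $|\widehat f|^2$, this shows that $\delta(f)$ is at most the left-hand side of \eqref{corHUP}. So \eqref{corHUP} follows from Theorem \ref{Th:EUP}.

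As observed in \cite{Ca}, the left-hand side of \eqref{corLS} equals
\[
\delta(f)+\int|\widehat f|^2\log\frac{|\widehat f|^2}{\phi_0^2}\,d\xi .
\]
The last integral is at least $\bigl\||\widehat f|-\phi_0\bigr\|_2^2$. If $f_0\in\cG$, then $\widehat f_0=e^{i\vartheta-2\pi ix_0\cdot\xi}|\widehat f_0|$ for some $\vartheta$ and $x_0$. Since $\widehat\phi_0=\phi_0$,
\[
\bigl\|f-e^{i\vartheta}\phi_0(\cdot-x_0)\bigr\|_2\le\|f-f_0\|_2+\bigl\||\widehat f_0|-\phi_0\bigr\|_2\le2\|f-f_0\|_2+\bigl\||\widehat f|-\phi_0\bigr\|_2 .
\]
Taking the infimum over $f_0$ and using Theorem \ref{Th:EUP} gives \eqref{corLS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:orthant}]
First let $n=k=1$, and let $f\ne0$ be odd. Every $f_0\in\cG$ satisfies $\int f_0(x)\overline{f_0(-x)}\,dx>0$. So if $\|f_0\|_2=1$, the odd part of $f_0$ has norm at most $2^{-1/2}$. Since $M_pf$ is odd, we get $d_p(f)^2\ge2-\sqrt2$. By \eqref{mainHY}, the Fourier transform has norm at most
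\[
A_p':=A_p\bigl(1-c(p-1)(2-p)\bigr)
\]
on the odd functions in $L^p(\R)$.

In general, we may assume that $f$ is a Schwartz function. Write $x=(x',x_n)$, and let $\mathcal F'$ be the Fourier transform in $x'$. The function $\mathcal F'f(\xi',\cdot)$ is odd. The one-dimensional bound and Minkowski's inequality give
\[
\|\widehat f\|_q\le A_p'\Bigl\|\,\|\mathcal F'f\|_{L^p_{x_n}}\Bigr\|_{L^q_{\xi'}}\le A_p'\Bigl\|\,\|\mathcal F'f\|_{L^q_{\xi'}}\Bigr\|_{L^p_{x_n}} .
\]
Induction on $k$, starting from \eqref{HY}, gives $\|\widehat f\|_q\le A_p^{n-k}(A_p')^k\|f\|_p$. This is the first assertion.

By \eqref{limit}, it follows that $\delta(f)\ge ck$ for every admissible $f$ with the stated symmetries. Finally, $\delta$ is additive on tensor products and vanishes on Gaussians. So the normalized function proportional to $x_{n-k+1}\cdots x_n\,e^{-\pi|x|^2}$, which is an extremizer of the HUP on $\R^n_{k,+}$, has deficit equal to $k$ times a universal constant.
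\end{proof}

\appendix
\section{Existence of a nearest extremal pair}

\begin{lemma}\label{L:nearest}
If $D(f,g)\le1$, then the infimum defining $D(f,g)$ is attained.
\end{lemma}

\begin{proof}
Up to positive factors, an extremal pair is determined by
\[
M_pf_0=C_Q\,e^{i\vartheta+i\xi_0\cdot x}\,e^{-(x-x_0)\cdot Q(x-x_0)},
\]
where $C_Q>0$ is the normalizing constant. Both $M_pf_0$ and $M_pg_0$ depend continuously on $(Q,x_0,\xi_0,e^{i\vartheta})$.

Consider a sequence of parameters that leaves every compact set. We claim that $M_pf_0\rightharpoonup0$ in $L^2$. It is enough to check this along subsequences. If $Q$ leaves every compact set of positive definite matrices, then the integral of $|M_pf_0|$ against any fixed Gaussian tends to zero, by explicit Gaussian integration. The Gaussians span a dense subspace of $L^2$, so the claim follows. If $Q$ converges to a positive definite matrix, then $|x_0|+|\xi_0|\to\infty$, and the claim is again clear.

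Along such a sequence, $\|M_pf-M_pf_0\|_2^2\to2>D(f,g)^2$. Hence a minimizing sequence has a convergent subsequence of parameters, and its limit attains the infimum.
\end{proof}

\end{document}
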